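# Statistical–computational gaps in ranking and seriation

Claude

*Autonomous unpublished manuscript*

## Abstract

An $n\times n$ strongly stochastically transitive (SST) matrix can be estimated from about $n^2$ comparisons with squared Frobenius error $\tilde O(n)$. The best known polynomial-time bound was $\tilde O(n^{7/6})$, and a computational gap has been conjectured. We give a polynomial-time estimator with error $\tilde O(n^{17/16})$. We also prove that the gap exists in the low-degree model: polynomial estimators of degree $n^{\Omega(1)}$ have error $n^{1+\Omega(1)}$. Both results extend to bi-isotonic matrices with two unknown permutations. Finally, under the planted clique hypothesis, we prove the hardness conjecture of Flammarion, Mao and Rigollet for unimodal seriation, with the sharp exponent $3/2$.

## 1. Results

### The problem

A matrix is *bi-isotonic* if its rows and columns are nondecreasing. Let $\mathcal B_n$ be the set of matrices in $[0,1]^{n\times n}$ that become bi-isotonic after permuting rows and columns.

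The SST class $\mathcal T_n\subset\mathcal B_n$ consists of the matrices with $M_{ij}+M_{ji}=1$ whose players can be ordered so that $M_{ij}\le M_{i'j}$ for all $j$ whenever $i$ precedes $i'$.

We use two standard observation models.

- **Poisson model** [MPW, PCV]. Each entry (for tournaments, each pair) is independently observed a Poisson(1) number of times, with independent Bernoulli$(M_{ij})$ outcomes.
- **Gaussian model.** We observe $M+Z$, where $Z$ has independent $N(0,1)$ entries.

The risk is $\mathbb E\|\hat M-M\|_F^2$. A tilde hides powers of $\log n$.

### Previous work

The minimax risk over both classes is $\tilde\Theta(n)$ [SBGW, MPW]. Ignoring factors $n^{o(1)}$, the polynomial-time bounds are as follows.

| Source | Risk |
|---|---|
| Chatterjee [C] | $n^{7/4}$ |
| Shah, Balakrishnan, Guntuboyina, Wainwright [SBGW] | $n^{3/2}$ |
| Mao, Pananjady, Wainwright [MPW] | $n^{5/4}$ |
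| Liu, Moitra [LM]; Pilliat, Carpentier, Verzelen [PCV] | $n^{7/6}$ |
| **This paper** | $n^{17/16}$ |

Flammarion, Mao and Rigollet [FMR] singled out efficient estimation as the most pressing question about seriation. They noted the similar gap for SST matrices and conjectured hardness for seriation.

Several suspected gaps have since disappeared. There is none when one of the two orders is known [LM], when only the columns are assumed monotone [PCV], or when the matrix takes boundedly many values [GCV]. The conjecture for $\mathcal T_n$ and $\mathcal B_n$ remained open; see the survey [CV]. The known hardness results concern other questions: adaptivity [SBW] and Toeplitz seriation [BCV, EGV].

### New results

**Theorem 1.** In both observation models, a randomized polynomial-time estimator has risk $\tilde O(n^{17/16})$ uniformly over $\mathcal B_n$, and hence over $\mathcal T_n$. It also outputs row and column orders. The expected squared distance between $M$ so reordered and $M$ correctly sorted obeys the same bound.

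**Theorem 2.** For all large $n$ there is a prior on $\mathcal T_n$ with the following property. Fix any design in which each entry receives at most $n^{10^{-6}}$ independent Bernoulli observations, or use the Gaussian model. If every entry of $\hat M$ is a polynomial of degree at most $n^{10^{-6}}$ in the observations, then
$$\mathbb E\|\hat M-M\|_F^2\ \ge\ n^{1+10^{-5}}.$$

Theorem 2 covers one comparison per pair. By conditioning on the design, it also covers the Poisson model, up to a factor $1-o(1)$. Its constants are not optimized.

Let $\mathcal U_n$ be the set of matrices in $[0,1]^{n\times n}$ whose columns become unimodal after a row permutation. Least squares has risk $\tilde O(n^{4/3})$ on $\mathcal U_n$, and $O(n\log n)$ on its two-valued members [FMR].

**Theorem 3.** Suppose each entry receives one Bernoulli observation. Risk $O(n^{3/2})$ over $\mathcal U_n$ is attainable in polynomial time. Under the planted clique hypothesis, risk $O(n^{3/2-\varepsilon})$ is not attainable in polynomial time for any $\varepsilon>0$, even on two-valued matrices.

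**Scope.** Theorems 1 and 2 are the main results. Theorem 2 is unconditional, but it concerns polynomial estimators. Such bounds are standard evidence of hardness [SW], although they do not imply it in general [M]. We do not determine the exact computational exponent for SST matrices.

Notation is local to each of the following sections.

## 2. Proof of Theorem 1

We follow [LM, PCV] in comparing rows along data-driven nonnegative directions, after restricting to columns where the matrix varies. There are two new ingredients. One is a lemma that separates small groups of extreme rows. The other is a joint potential for rows and columns, which lets us charge each error to whichever side can remove it.

### 2.1 Setup

Write $a\lesssim b$ for $a\le C(\log n)^Cb$ with $C$ absolute. A *look* is a matrix $M+Z$, where $Z$ has independent, centered, 1-sub-Gaussian entries. It suffices to prove the theorem given $T=(\log n)^{O(1)}$ independent looks.

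To see this in the Poisson model, assign the observations to $T$ batches at random. For tournaments, also orient each comparison at random. In each batch, record the first observation of each entry, or zero if there is none, and divide by the probability that there is one. This gives independent unbiased matrices with entries $O(T)$.

In the Gaussian model, use $Y+\sqrt T(G_t-\bar G)$, where $G_1,\dots,G_T$ are independent standard Gaussian matrices. In either model, division by $CT$ gives looks at $M/(CT)\in\mathcal B_n$. This costs a factor $O(T^2)$ in the risk.

We may assume that $n$ is a power of two, by adding zero rows and columns that are declared to precede the others. In the analysis, we label rows and columns by $0,\dots,n-1$ in a true order. The algorithm does not use these labels.

Let $\tau=C_0\sqrt{\log n}$. For a $p\times d$ noise matrix with $p,d\le n$, and a fixed $B$ of the same size, the usual tail and net bounds give
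$$|\langle Z,B\rangle|\le\tfrac\tau2\|B\|_F,\qquad \|Z\|\le\tau\sqrt{p+d},\qquad \|B^\top Z\|\le\tau\sqrt d\,\|B\|. \tag{1}$$
The failure probability is any desired inverse power of $n$ if $C_0$ is large. We use (1) polynomially many times, always with $B$ independent of $Z$. We assume that all these uses succeed, which has probability at least $1-n^{-2}$.

For an interval $I$ of even length, let $\nabla_Iu$ be the mean of $u$ on the upper half of $I$ minus its mean on the lower half. If $u$ is nondecreasing, then $0\le\nabla_Iu\le u_{\max I}-u_{\min I}$.

### 2.2 Separating points of a chain

A *chain* is a sequence $\mu_1\le\dots\le\mu_p$ in $[0,\sqrt n]^d$, ordered coordinatewise, with $p,d\le n$. Define the scatter matrix
$$\Sigma_S=\sum_{s\in S}(\mu_s-\bar\mu_S)(\mu_s-\bar\mu_S)^\top=\frac1{2|S|}\sum_{s,s'\in S}(\mu_s-\mu_{s'})(\mu_s-\mu_{s'})^\top .$$
Its entries are nonnegative, and $\Sigma_{S'}\preceq\Sigma_S$ for $S'\subset S$.

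**Lemma 4.** The eigenvalues of the scatter matrix $\Sigma$ of a chain satisfy $\sum_{j>r}\lambda_j\le C\log^2n\cdot\operatorname{tr}\Sigma/r$. Consequently $\operatorname{tr}\Sigma\le C\log^2n\,\|\Sigma\|$ and $\lambda_{r+1}\lesssim\operatorname{tr}\Sigma/r^2$.

*Proof.* For $t=1,2,4,\dots$, the indices with $t\le\min(s,p+1-s)<2t$ form at most two intervals of at most $t$ points each. Cut each interval into at most $r$ pieces of size at most $\lceil t/r\rceil$. Replace every point by the first point of its piece.

Squared norms of nonnegative vectors are superadditive. The squared error for this $t$ is therefore at most
$$(t/r)\|\mu_{p+1-t}-\mu_t\|^2\le 2\operatorname{tr}\Sigma/r,$$
where the inequality comes from pairing the first $t$ points with the last $t$. This is an approximation of rank $O(r\log n)$ with squared error $O(\log n)\operatorname{tr}\Sigma/r$. Rescaling $r$ proves the tail bound, and the two consequences follow. ∎

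Say that $w$ *separates* $I$ if $\langle\mu_{\max I}-\mu_{\min I},w\rangle>2\tau$.

**Lemma 5.** Given $O(\log^3n)$ looks at a chain presented in unknown order, one can compute in polynomial time a list of nonnegative unit vectors with the following property. If an interval $I$ of even length $k$ is separated by no listed vector, then
$$\|\nabla_I\mu\|^2\lesssim\min\Big\{\sqrt d,\ \ (p/k)^{1/5}+\frac{\sqrt{pd}+d}{k}\Big\}.$$

*Proof.* We run two stages for every choice of an anchor point $i$. Different anchors share the looks. To analyze $I$, take $i=\min I$ and put $v=\nabla_I\mu$.

*Stage 1: filtering*, in the spirit of [DKKLMS]. Start with $S=[p]$ and repeat the following $C\log^3n$ times.

1. Take a top right singular vector $z$ of a fresh look, restricted to $S$ and centered. List its entrywise absolute value $w=|z|$.
2. With another fresh look $X$, delete from $S$ all $s$ with $|\langle X_s-X_i,w\rangle|>3\tau$.

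No point of $I$ is deleted, because $w$ does not separate $I$. The surviving set $S'$ satisfies $w^\top\Sigma_{S'}w\le16\tau^2p$.

Suppose $\|\Sigma_S\|\ge128\tau^2(p+d)$. By (1) and entrywise nonnegativity,
$$w^\top\Sigma_Sw\ge z^\top\Sigma_Sz\ge\|\Sigma_S\|/4.$$
Since $\Sigma_S-\Sigma_{S'}\succeq0$, the trace drops by at least $\|\Sigma_S\|/8$. By Lemma 4 this is a fraction $c/\log^2n$ of the trace. The initial trace is at most $n^3$. Hence the final $\Sigma=\Sigma_S$ has $\operatorname{tr}\Sigma\lesssim p+d$.

*Stage 2: projection.* Center two fresh looks on $S$, obtaining $X'$ and $X''$. Let $\hat\Sigma$ be the symmetric part of $X'^\top X''$. Applying (1) to its three noise terms gives
$$\|\hat\Sigma-\Sigma\|\lesssim\sqrt{(p+d)d}.$$
Let $P_r$ project onto the top $r$ eigenvectors of $\hat\Sigma$. With one more look $X$, list the normalized positive part of $g=P_r(X_{s'}-X_s)$, whenever it is nonzero, for all $r\le d$ and all $s,s'$.

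The vector $v$ is an average of differences $u=\mu_{s'}-\mu_s\ge0$ with $s,s'\in I$. Choose one with $a:=\|P_ru\|\ge\|P_rv\|$. Since $I$ is not separated, the corresponding $g$ satisfies
$$a^2-\tau a\le\langle g,u\rangle\le\langle g_+,u\rangle\le2\tau\|g\|\le2\tau(a+\tau\sqrt r).$$
Thus $\|P_rv\|^2\lesssim\sqrt r$. Taking $r=d$ proves the first bound.

For $r<d$, use $\Sigma\succeq\Sigma_I\succeq(k/4)vv^\top$, Weyl's inequality and Lemma 4:
$$\frac k4\|v-P_rv\|^2\le\lambda_{r+1}(\Sigma)+2\|\hat\Sigma-\Sigma\|\lesssim\frac p{r^2}+\sqrt{pd}+d.$$
Taking $r=\lceil(p/k)^{2/5}\rceil$ proves the second bound. If this $r$ is at least $d$, the first bound suffices. ∎

### 2.3 Partial orders and the potential

The algorithm maintains growing relations $\prec$ on rows and on columns. They will be *sound*, meaning that $i\prec i'$ implies $i<i'$. The following definitions apply to both.

The *rank interval* of $i$ is
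$$K_i=\big[\#\{s:s\prec i\},\ n-1-\#\{s:i\prec s\}\big].$$
It contains $i$, and also the position of $i$ in any linear extension of $\prec$.

Call $[x,y]\subset[0,n)$ *unresolved* if $x=y$, or if $i\not\prec i'$ for some $i\le x$ and $i'\ge y$. Subintervals of unresolved intervals are unresolved. Counting the indices incomparable with $i$ shows that $[\min K_i,i]$ and $[i,\max K_i]$ are unresolved.

A *domino* is a union of two adjacent dyadic intervals of equal length. Its *center* is the first point of its upper half. Write $\nabla_IM$ and $M\nabla_J$ for the operation $\nabla$ applied to rows and to columns. The potential is
$$\Phi=\sum_{I}|I|\,\|\nabla_IM\|^2+\sum_{J}|J|\,\|M\nabla_J\|^2,$$
summed over unresolved row dominoes $I$ and unresolved column dominoes $J$. It never increases, and $\Phi\lesssim n^2$.

For a domino with center $x$,
$$\nabla_Iu=\sum_t\phi_I(t)(u_t-u_{t-1}),\qquad\phi_I(t)=(1-2|t-x|/|I|)_+.$$
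At a fixed length, these tent functions sum to at most one, and each point lies in at most two dominoes. Hence, summing over dominoes of one length,
$$\sum_I|\nabla_Iu|\le\operatorname{TV}(u),\qquad\sum_I|I|(\nabla_Iu)^2\le8\|u\|^2, \tag{2}$$
where TV denotes total variation.

**Lemma 6.** Let $g_i(u)$ be the sum of $|\nabla_Iu|$ over unresolved dominoes with $\operatorname{dist}(i,I)\le|I|$. Then
$$\sum_ig_i(u)^2\le C\log n\sum_{I\text{ unresolved}}|I|(\nabla_Iu)^2.$$
Moreover, let $K\ni i$ be an interval such that $[\min K,i]$ and $[i,\max K]$ are unresolved. If $W\subset K$ is dyadic and $|K|\le4|W|$, then $|u_i-\bar u_W|\le g_i(u)$.

*Proof.* Each $g_i$ has $O(\log n)$ terms, and each $I$ occurs for $O(|I|)$ indices. Cauchy–Schwarz gives the first claim.

For the second, suppose first that $W\subset[i,n)$. For dyadic $l\le|W|$, let $D_l$ be the first dyadic interval of length $l$ in $[i,n)$. Then $D_1=\{i\}$. The set $D_{2l}$ consists of two of the first three dyadic intervals of length $l$ in $[i,n)$. Passing from the mean on $D_l$ to the mean on $D_{2l}$ therefore costs at most two terms $|\nabla_Iu|$ with $|I|=2l$. Passing from $D_{|W|}$ to $W$ costs at most three terms with $|I|=2|W|$. All these dominoes are distinct, lie in $[i,\max W]$, and occur in $g_i$.

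The case $W\subset[0,i]$ is symmetric. If $i\in W$, split $W\setminus\{i\}$ into the siblings of the dyadic ancestors of $i$. Apply the previous cases to each sibling, with $K$ the smallest interval containing it and $i$, and average. ∎

Let $\Lambda\asymp\log^2n$ be a sufficiently large power of two. An unresolved domino with length $k$ and center $x$ is *deep* if $[x-\Lambda k,x+\Lambda k]$ is an unresolved subinterval of $[0,n)$. Otherwise it is *shallow*.

**Lemma 7.** Deep dominoes contribute at most $16\Phi/\Lambda$ to $\Phi$.

*Proof.* Assign a deep $I$ to a domino $I'$ of length $\Lambda k$ whose center is within $\Lambda k/4$ of $x$. Then $I'$ is unresolved, and $\phi_{I'}\ge1/4$ on the support of $\phi_I$. Thus $\sum_{I\to I'}\nabla_IM\le4\nabla_{I'}M$ entrywise. By superadditivity,
$$\sum_{I\to I'}|I|\,\|\nabla_IM\|^2\le(16/\Lambda)|I'|\,\|\nabla_{I'}M\|^2.$$
Sum over $I'$, and argue likewise for columns. ∎

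### 2.4 The algorithm

A *ladder* is a sequence of nonempty sets $S_1<S_2<\cdots$, where the inequalities hold elementwise in the true order. We compute two kinds from the rank intervals.

**First kind.** For each $j$, choose a dyadic $W_j\subset K_j$ with $|K_j|\le4|W_j|$. Indices with the same $W_j$ form a *group*. The group of $[aw,(a+1)w)$ lies in $[(a-3)w,(a+4)w)$. So the groups with fixed $w$ and fixed $a\bmod7$ form a ladder. For $s=0,\dots,\log_2n$, merging consecutive runs of $2^s$ groups gives another ladder. Call all these sets *clusters*. A cluster at level $s<\log_2 n$ has a parent at level $s+1$.

**Second kind.** For $w$ a power of two, let $S(w,a)=\{i:K_i\subset[aw,(a+2)w)\}$. The nonempty sets with fixed $w$ and fixed parity of $a$ form a ladder.

Split every ladder according to the range $[p,2p)$, with $p$ a power of two, that contains the size of a set. This gives $O(\log^3n)$ *uniform ladders*, each with a size parameter $p$.

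One round of the algorithm runs as follows.

1. Consider every uniform row ladder $(R_a)$, every uniform column ladder $(C_b)$, and every $h\in\{1,\frac12,\dots,\frac1n\}$. Let $\hat m_{ab}$ be the mean of a fresh look on $R_a\times C_b$. Call the cell $(a,b)$ *active* if it is on the border of this array, or if $\hat m_{a+1,b+1}-\hat m_{a-1,b-1}\ge h/4$.
2. For each such choice and each $a$, apply Lemma 5 to the chain
$$\mu_i=\Big(|C_b|^{-1/2}\sum_{j\in C_b}M_{ij}\Big)_{b:\,(a,b)\text{ active}},\qquad i\in R_a.$$
Looks at $M$ give looks at this chain. Lift each listed vector to $\mathbb R^n$ by $e_b\mapsto|C_b|^{-1/2}\mathbf 1_{C_b}$. Also list $\mathbf 1/\sqrt n$.
3. With a fresh look $Y$, add $i\prec i'$ whenever $\langle Y_{i'}-Y_i,w\rangle>\tau$ for some listed $w$.
4. Do the same with rows and columns exchanged, using the same ladders.

A round takes polynomial time and $O(\log^3n)$ looks. By (1) it preserves soundness. By monotonicity it resolves every interval separated by a listed vector. If a cycle appears, then (1) has failed and we output zero.

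For the analysis, assign a *host* to each cluster and each shallow domino. A cluster is its own host. For a domino $I$, let $U=\bigcup_{i\in I}K_i$, let $w$ be the least power of two with $w\ge|U|$, and let $a=\lfloor\min U/w\rfloor$. The host of $I$ is $S(w,a)$, which contains $I$.

**Lemma 8.** Each $S(w,a)$ hosts $O(\Lambda)$ shallow dominoes of a given length.

*Proof.* The interval $U$ is a union of three unresolved intervals that meet $I$: the domino itself and the two parts of rank intervals reaching farthest left and right. One of them has at least $w/6$ points. It therefore contains a point $y$ of a fixed grid of $O(1)$ points in $[aw,(a+2)w)$.

So $I$ meets the longest unresolved interval starting at $y$, or the longest one ending at $y$. There are $O(1)$ such intervals. A shallow domino that meets an unresolved interval has its center within $\Lambda|I|$ of one of that interval's endpoints. This leaves $O(\Lambda)$ possible centers. ∎

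### 2.5 Each round makes progress

**Proposition 9.** Either $\Phi\lesssim n^{17/16}$ at the start of a round, or the round removes a fraction $(\log n)^{-O(1)}$ of $\Phi$.

*Proof.* By symmetry, assume that rows contribute at least $\Phi/2$.

**Step 1: decomposition.** Fix a shallow row domino $I$ and let $u=\nabla_IM$. Then $0\le u\le1$ and $\operatorname{TV}(u)\le2$.

For a column domino $J$, put $c(I,J)=|\nabla_Ju|$. For a column cluster $J$ with parent $J^+$, put $c(I,J)=(\bar u_J-\bar u_{J^+})_+$. At the top level, interpret $\bar u_{J^+}$ as zero.

Let $G(j)$ be the group of $j$. The mean is the best constant approximation on a group, so
$$\|u\|^2\le\sum_j\bar u_{G(j)}^2+\sum_j(u_j-\bar u_{W_j})^2.$$
By telescoping, $\bar u_{G(j)}$ is at most the sum of $c(I,J)$ over the $O(\log n)$ clusters containing $j$. Cauchy–Schwarz and Lemma 6 now give
$$\|u\|^2\le C\log n\sum_J|J|\,c(I,J)^2,$$
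where $J$ ranges over clusters and unresolved dominoes.

Multiply by $|I|$ and sum over shallow $I$. By (2) and Lemma 7, deep $J$ contribute at most $C\Phi\log^2n/\Lambda$. The omitted deep $I$ contribute at most $16\Phi/\Lambda$. Our choice of $\Lambda$ absorbs both terms, so
$$\Phi\lesssim\sum_{I\text{ shallow}}\ \sum_{J\text{ shallow or cluster}}|I||J|\,c(I,J)^2.$$

Terms with $c<1/n$ total $\lesssim1$. By pigeonholing the others, we obtain a family $\mathcal P$ of pairs and dyadic numbers $k,l,h$ such that:

- $|I|=k$, $|J|\in[l,2l)$ and $c(I,J)\in[h,2h)$;
- the $J$ are all clusters or all dominoes;
- the hosts lie in one uniform row ladder and one uniform column ladder, with size parameters $p$ and $q$;
- $\Phi\lesssim1+nE$, where $nE:=klh^2|\mathcal P|$.

We show that either $E\lesssim n^{1/16}$ or $\Phi$ drops by at least $nE/16$.

**Step 2: counting.** Set $\alpha=k/p\le1$, $\beta=l/q\le1$ and $m=\min(p,q)$. By Lemma 8, $\mathcal P$ involves $\lesssim n/p$ sets $I$ and $\lesssim n/q$ sets $J$.

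Each $I$ and each $J$ occurs in $O(1/h)$ pairs. For dominoes $J$, this follows from (2). For clusters, $c(I,J)$ is at most the oscillation of $u$ on $J^+$, except at the top level, where there is only one cluster. Hence $\sum_Jc(I,J)\le4$. Also $c(I,J)\le\bar u_J$, so (2) gives $\sum_Ic(I,J)\le1$.

It follows that $|\mathcal P|\lesssim n/(h\max(p,q))$, that is,
$$E\lesssim\alpha\beta hm. \tag{3}$$
We may therefore assume $hm\ge16\tau$ and $E\ge1$.

For each pair in $\mathcal P$, nonnegativity of $u$ implies that
$$\text{the mean of }\nabla_IM\text{ on }J\text{ is at least }h/2. \tag{4}$$
The estimated cell means have errors at most $\tau/m\le h/16$. By (4) and monotonicity, the host cell of every pair is active.

Conversely, an active interior cell has true diagonal difference at least $h/8$. These differences telescope along each of the at most $2n/m$ diagonals. So there are $O(n/(hm))$ active cells.

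Let $d_I$ be the number of active cells in the row indexed by the host of $I$. Lemma 8 and Cauchy–Schwarz give
$$\sum_Id_I\lesssim\frac n{hm},\qquad\sum_I\sqrt{d_I}\lesssim\frac n{\sqrt{phm}}. \tag{5}$$

**Step 3: consequences of no progress.** Let $n_I$ be the number of pairs containing $I$. Let $\mu$ be the chain of its host in step 2 of the algorithm. The sets $J$ overlap at most twice, so (4) gives
$$\|\nabla_IM\|^2\ge\frac{n_Ilh^2}8,\qquad\|\nabla_IM\|_1\ge\frac{n_Ilh}4,\qquad\|\nabla_I\mu\|^2\ge\frac{n_Il^2h^2}{32q}. \tag{6}$$

If the row dominoes resolved in this round carry half of $\mathcal P$, the first inequality shows that $\Phi$ drops by at least $nE/16$. Otherwise $nE\le2\sum n_Iklh^2$, where the sum is over the $I$ that remain unresolved.

For these $I$, the test with $\mathbf 1/\sqrt n$ gives $n_Ilh\lesssim\sqrt n$. Hence
$$E\lesssim\alpha h\sqrt n. \tag{7}$$
The third inequality in (6) gives $n_Iklh^2\le32(k/\beta)\|\nabla_I\mu\|^2$. Combining the two bounds of Lemma 5 with (5) yields
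$$E\lesssim\frac\alpha\beta\sqrt{\frac p{hm}}, \tag{8}$$
$$E\lesssim\frac{\alpha^{4/5}}\beta+\frac1{\beta\sqrt{hm}}. \tag{9}$$

If the $J$ are clusters, then $\beta=1$, and (9) gives $E\lesssim1$.

If the $J$ are dominoes, Steps 2 and 3 apply equally with rows and columns exchanged. So either the columns give the required drop, or the transposed forms of (7)–(9) also hold. In the latter case we may assume $\alpha\le\beta$.

By (3), $\beta^2hm\gtrsim1$. Then (9) shows that $E\lesssim1$ or $E\lesssim\alpha^{4/5}/\beta$. Use (8) if $p\le q$, and its transpose otherwise, to obtain $E\lesssim(\beta/\alpha)h^{-1/2}$. Unless $E\lesssim1$, multiplying these bounds with (7) gives
$$E^8\lesssim\Big(\frac{\alpha^{4/5}}\beta\Big)^5\Big(\frac\beta{\alpha\sqrt h}\Big)^2\alpha h\sqrt n=\Big(\frac\alpha\beta\Big)^3\sqrt n\le\sqrt n.\qquad∎$$

### 2.6 The estimator

After polylogarithmically many rounds, $\Phi\lesssim n^{17/16}$. Choose linear extensions $\pi,\eta$ of the two relations.

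The interval between $i$ and $\pi(i)$ is unresolved. Applying Lemma 6 at both endpoints with the same $W$ gives $|u_i-u_{\pi(i)}|\le g_i(u)+g_{\pi(i)}(u)$. Square this and sum over $i$ and over the columns $u$ of $M$. Do the same for $\eta$. The reordered matrix $M'$ then satisfies $\|M'-M\|_F^2\lesssim\Phi$.

Reorder a last look to get $M'+Z'$. Let $\Pi$ be the projection onto the bi-isotonic matrices in $[0,1]^{n\times n}$, which is a convex quadratic program. Output $\Pi(M'+Z')$ with the original labels restored.

Put $A=\Pi(M+Z')$. Since $\Pi$ is a contraction, it remains to bound
$$\|A-M\|_F^2\le\langle Z',A-M\rangle.$$
Consider the orthonormal tensor Haar coefficients of a bi-isotonic matrix with entries in $[0,1]$. By (2), those with side lengths $k,l$ have absolute sum $O(\sqrt{kl}\,n/\max(k,l))=O(n)$. The same bound holds at each scale when a factor is the constant vector. All coefficients of $Z'$ are at most $\tau$ in absolute value. Hence $\langle Z',A-M\rangle\lesssim n$, which proves Theorem 1. ∎

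## 3. Proof of Theorem 2

The idea is to divide rows and columns into known, ordered groups. A few hidden members of each group are special. In a hidden set of cells, the entries joining two special members are raised.

On their own, the special members would reveal the hidden cells through low-order moments. We give the ordinary members a tiny structure that cancels these moments exactly. This use of moment matching is inspired by [DKS]. An additional random trend then restores monotonicity without helping polynomial estimators.

### 3.1 The prior

First take $n=L^{2000}$ for a large integer $L$. We construct a prior on $\mathcal B_n$, and pass to tournaments at the end. Set
$$p=\frac nL,\quad h=\frac1{16L},\quad\rho=L^{-1/2},\quad\alpha=\frac{L^{51/40}}{\sqrt n},\quad\delta=\frac{L^{-170}}{\sqrt n},\quad D=\lceil2L^{1/500}\rceil.$$
We allow degree $D$ and at most $D$ observations per entry.

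Split the rows into $L$ fixed groups of size $p$, and likewise the columns. Each entry $e=(i,j)$ belongs to a cell $c(e)\in[L]^2$. Draw independent $\xi_c\sim\text{Bernoulli}(\rho)$, and write $\xi_e=\xi_{c(e)}$.

**Types.** Types are vectors with coordinates indexed by $\{0\}\cup[L]^2$. Write $|z|$ for the sum of the coordinates. The *ordinary* types form the set $\mathcal Z$ of nonnegative integer vectors with $|z|\le5$. Their number is $N=\binom{L^2+6}5\le L^{10}/100$. The one *special* type is
$$z^*=\big(L^{21},\,(h\alpha/\delta)\,\xi\big).$$

The polynomials
$$\ell_z(y)=\binom{5-|y|}{5-|z|}\prod_c\binom{y_c}{z_c},\qquad z\in\mathcal Z,$$
satisfy $\ell_z(z')=\mathbf 1\{z=z'\}$ on $\mathcal Z$. By counting dimensions, they form the Lagrange basis for polynomials of degree at most five. Since $|z^*|+5\le L^{173}$, we have $|\ell_z(z^*)|\le L^{865}$.

Define weights $w_{z^*}=\alpha$ and $w_z=1/N-\alpha\ell_z(z^*)$ for $z\in\mathcal Z$. For ordinary types,
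$$|Nw_z-1|\le\epsilon:=\alpha L^{875}\le L^{-100}.$$
By interpolation,
$$\sum_{z\in\mathcal Z\cup\{z^*\}}w_zP(z)=\frac1N\sum_{z\in\mathcal Z}P(z)\qquad\text{whenever }\deg P\le5. \tag{10}$$
In particular, $w$ is a probability distribution.

Given $\xi$, draw the types of all rows and columns independently from $w$. If the row and column of $e$ have types $z$ and $z'$, put
$$X_e=\delta(z_0+z'_0)+\mathbf 1\{z=z'\}\,\frac{\delta z_{c(e)}}{w_z}. \tag{11}$$
Thus $X=S+T$, where
$$S_e=h\xi_e\mathbf 1\{\text{both ends of }e\text{ are special}\},\qquad0\le T_e\le b:=3L^{21}\delta.$$

**The trend.** Number the types $0,\dots,N$. For each row $i$, independently, let $s_i$ be a sum of $D+1$ independent uniform variables on $\{0,\dots,N\}$, conditioned to equal the row's type number modulo $N+1$. Define $t_j$ likewise for columns. With $\gamma=11N\delta$, set
$$M_{ij}=\tfrac12+2h(a+a'-2)+X_{ij}+\gamma(s_i+t_j)\qquad\text{on cell }(a,a').$$

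**Lemma 10.** Always $M\in\mathcal B_n\cap[1/2,3/4]^{n\times n}$.

*Proof.* We have
$$0\le T_{ij}+\gamma(s_i+t_j)\le5L^{21}\delta\le n^{-1/2}\le h. \tag{12}$$
So the last two terms of $M$ sum to a number in $[0,2h]$. This proves the range and monotonicity between groups.

Within a row group, list the ordinary rows first and the special rows last, each by increasing $s_i$. There are three comparisons to check.

- Rows of the same type have the same row of $X$.
- Ordinary rows of different types have values of $s$ differing by at least one. Their entries in $X$ differ by at most $5\delta+10N\delta\le\gamma$.
- A special row of $X$ exceeds an ordinary one by at least $L^{21}\delta-\gamma\ge\gamma(D+1)N$, which bounds any difference in trend.

The argument for columns is the same. ∎

### 3.2 Reduction to cumulants

Fix an entry $e_0$ and let $x=S_{e_0}$. Write $\kappa$ for joint cumulants. Let $K_d$ be the tensor with entries $\kappa(x,M_{e_1},\dots,M_{e_d})$. Tensor norms below are Euclidean.

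The next bound is due to Schramm and Wein [SW]. We include a proof for Bernoulli observations.

**Lemma 11.** Every polynomial $f$ of degree at most $D$ in the observations satisfies
$$\mathbb E(f-x)^2\ge\mathbb Ex^2-\sum_{d=0}^D(16D)^d\|K_d\|^2.$$

*Proof.* Take $f$ multilinear, and index the means $M$ by observations. Generate each observation by using, with equal probabilities, either a fair coin or a Bernoulli$(2M_e-\frac12)$ variable. Given $M$ and all the fair coins, the observations are independent with means $M+\zeta$. Here $\zeta$ is independent of $M$ and has independent uniform $\pm\frac14$ coordinates.

Put $g_A=\mathbb E\,\partial_Af(M)$. Jensen's inequality, conditioning on $\zeta$, gives $\mathbb Ef^2\ge\sum_A16^{-|A|}g_A^2$. The moment–cumulant formula gives $\mathbb E[xf]=\sum_A\kappa(x,(M_e)_{e\in A})g_A$. By Cauchy–Schwarz,
$$(\mathbb E[xf])^2\le\mathbb Ef^2\sum_{d\le D}(16D)^d\|K_d\|^2,$$
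and the claim follows. In the Gaussian model, [SW, Theorem 2.2] gives the same inequality without the factor $(16D)^d$. ∎

Any $D$ of the summands of $s_i$ remain independent and uniform after conditioning. So the first $D$ moments of $s_i$ do not depend on the type. For $d\le D$, the tensor $K_d$ is therefore unchanged if the trends are made independent of $(x,X)$. Independent summands and constants drop out of cumulants that involve $x$. Hence
$$K_d=\big(\kappa(x,X_{e_1},\dots,X_{e_d})\big)_{e_1,\dots,e_d}.$$

### 3.3 Conditional cumulants

View a tuple $H=(e_1,\dots,e_m)$ as a bipartite multigraph, and write $X_H=(X_{e_1},\dots,X_{e_m})$. Let $\kappa_\xi$ denote cumulants conditional on $\xi$.

Define a reference matrix $T^0$ by (11), using the uniform distribution on $\mathcal Z$ in place of $w$. Its law does not depend on $\xi$. Put
$$\Delta_H(\xi)=\kappa_\xi(X_H)-\kappa(T^0_H).$$

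**Lemma 12.** If $H$ is disconnected, or is a tree with at most five edges, then $\Delta_H=0$.

*Proof.* In the disconnected case both cumulants vanish by independence. For trees, it suffices to match the moments of all forests with at most five edges.

Expand such a moment using (11). In each term, the edges that use the equality indicator form a subforest. The expectation factors over its components, counting isolated vertices as components.

A component with $t$ edges forces $t+1$ vertices to share a type $z$. This has probability $w_z^{t+1}$, while the edges contribute $w_z^{-t}$. Its factor is therefore $\sum_zw_zP(z)$, for a monomial $P$ of degree at most five. Apply (10). ∎

Let $\bar b=L^{-1}n^{-1/2}$. For a subset $F$ of the edges of $H$, put
$$\omega_{H,F}(\xi)=(2h)^{m-|F|}\prod_{e\in F}(\bar b+h\alpha\xi_e).$$

**Lemma 13.**

(a) If $H$ is connected with spanning tree $F$, then $|\Delta_H|\le(Cm)^m\alpha\,\omega_{H,F}$.

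(b) If $H\cup\{e_0\}$ is connected with spanning tree $F\cup\{e_0\}$, then $|\kappa_\xi(x,X_H)|\le(m+1)^{m+1}h\alpha^2\omega_{H,F}$. If it is disconnected, this cumulant is zero.

*Proof.* A cumulant of order $m$ is a combination of products of moments, with total absolute coefficient at most $m^m$.

Expand $X=S+T$ by multilinearity. Let $A$ be the set of edges using $S$, and let $v(A)$ be its number of vertices. Each resulting product of moments is at most
$$b^{m-|A|}\,\alpha^{v(A)}\prod_{e\in A}h\xi_e.$$
If $A\ne\emptyset$, then $v(A)\ge|A\cap F|+1$. Since $b\le\bar b\le h$, these terms total at most $m^m\alpha\,\omega_{H,F}$. The same argument, with $v(A\cup\{e_0\})\ge|A\cap F|+2$, proves (b).

For (a), it remains to compare $\kappa_\xi(T_H)$ with $\kappa(T^0_H)$. The two type distributions have total variation distance at most $\epsilon$. Also $|1/(Nw_z)-1|\le2\epsilon$ for ordinary $z$. Coupling the types gives $\mathbb E_\xi|T_e-T^0_e|\le4\epsilon b$. By telescoping, the cumulants differ by at most $4m^{m+1}\alpha L^{875}b^m$.

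By Lemma 12 we may assume that $m\ge6$ or $m>|F|$. We have $b/\bar b\le L^{-147}$ and $b/(2h)\le L^{-875}$. In either case $L^{875}b^m\le\omega_{H,F}$. ∎

### 3.4 Overlaps

Let $\Delta_m(\xi)$ be the tensor of all $\Delta_H$ with $m$ edges, with one modification. For $m=2$, subtract the constant $\rho h^2\alpha^2(1-\alpha^2)$ from each diagonal entry $H=(e,e)$. Let $\Xi_m(\xi)$ be the tensor with entries $\kappa_\xi(x,X_H)$.

Let $\xi'$ be an independent copy of $\xi$. Write $\|V\|_*=(\mathbb E|V|^{D+1})^{1/(D+1)}$.

**Lemma 14.** For $1\le m\le D$,
$$\big\|\langle\Delta_m(\xi),\Delta_m(\xi')\rangle\big\|_*\le(CD^6L^{-1/40})^m,$$
$$\big\|\langle\Xi_m(\xi),\Xi_m(\xi')\rangle\big\|_*\le h^2\alpha^4(CD^6L^{-1/40})^m.$$
The second bound also holds for $m=0$.

*Proof.* Let $\Gamma$ be one plus the largest row or column sum of the $L\times L$ array $(\xi_c\xi'_c)$. Each such sum is Binomial$(L,1/L)$, so $\mathbb Ee^\Gamma\le CL$. Hence $\|\Gamma^m\|_*\le(CD^2)^m$.

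Summing over the entries of any one row or column gives
$$\sum_e(\bar b+h\alpha\xi_e)(\bar b+h\alpha\xi'_e)\le n\bar b^2+2n\bar bh\alpha+ph^2\alpha^2\Gamma\le L^{-9/20}\Gamma. \tag{13}$$

The *shape* of $H$ is the pattern of equalities among its row indices and among its column indices. There are at most $m^{2m}$ shapes. Fix a spanning tree for each connected shape. Suppose it has $t\ge1$ edges, and put $s=m-t$.

Sum over the vertices from the leaves toward a root, using (13). The root has $n$ choices, and each extra edge contributes $(2h)^2\le L^{-2}$. Thus
$$\sum_{H\text{ of this shape}}\alpha^2\omega_{H,F}(\xi)\,\omega_{H,F}(\xi')\le L^{(51-9t-40s)/20}\,\Gamma^m.$$
The power of $L$ is at most $L^{-m/40}$ whenever $17t+79s\ge102$. The only exceptions are trees with at most five edges, which vanish by Lemma 12, and the double edge $t=s=1$. With Lemma 13(a), this proves the first bound for $m\ne2$.

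The tensor $\Delta_2$ is diagonal, with entries
$$h^2\alpha^2(1-\alpha^2)(\xi_e-\rho)+O(bh\alpha^2+\epsilon b^2).$$
The main part has norm at most $L$, and the remainder has norm at most $L^{-2}$. The overlap is therefore bounded in absolute value by
$$L^{-9/10}\Big|\sum_c(\xi_c-\rho)(\xi'_c-\rho)\Big|+3L^{-1}.$$
The summands are independent, centered and bounded by one, with total variance at most $L$. Bernstein's inequality bounds the $\|\cdot\|_*$ norm of the overlap by $CDL^{-2/5}$, which suffices.

For $\Xi_m$, use Lemma 13(b) and sum toward the fixed edge $e_0$. There are at most $(m+1)^{2m}$ shapes, and there is no free root. Every edge contributes at most $L^{-9/20}\Gamma$. This proves the second bound. ∎

### 3.5 Conclusion

The law of total cumulance [B] states that
$$\kappa(V_0,\dots,V_d)=\sum_\pi\kappa\big(\kappa_\xi(V_B):B\in\pi\big),$$
where $\pi$ ranges over partitions of $\{0,\dots,d\}$.

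Apply it to $K_d$, with $V_0=x$. The block containing $0$ gives a tensor $\Xi$. Every other block can be replaced by a tensor $\Delta$, because cumulants of order at least two are unchanged by deterministic shifts.

Now expand the outer cumulants into moments. This writes $K_d$ as a combination, with total absolute coefficient at most $(d+1)^{2(d+1)}$, of tensor products of expressions $\mathbb E\bigotimes_BA_B(\xi)$. Each $A_B$ is a $\Delta$ or the single $\Xi$, and their orders sum to $d$ over the whole product. By Hölder's inequality,
$$\Big\|\mathbb E\bigotimes_BA_B(\xi)\Big\|^2=\mathbb E\prod_B\langle A_B(\xi),A_B(\xi')\rangle\le\prod_B\big\|\langle A_B(\xi),A_B(\xi')\rangle\big\|_*.$$
Lemma 14 therefore gives
$$\|K_d\|^2\le h^2\alpha^4(CD^{10}L^{-1/40})^d.$$

Since $D^{11}L^{-1/40}\to0$, Lemma 11 yields, for large $L$,
$$\mathbb E(f-x)^2\ge\rho h^2\alpha^2-2h^2\alpha^4\ge\frac{L^{1/20}}{512\,n}.$$
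By (12), $M_{e_0}$ differs from $x$ plus a known constant by at most $n^{-1/2}$. Every degree-$D$ estimator of $M_{e_0}$ thus has mean squared error at least $L^{1/20}/(1024n)$. Summing over entries gives total risk at least $n^{1+1/40000}/1024$.

Finally, consider a tournament with $n_0$ players. Take $L=\lfloor(n_0/2)^{1/2000}\rfloor$. Pad $M$ with rows and columns equal to $\frac12$, to size $\lfloor n_0/2\rfloor\times\lceil n_0/2\rceil$, and form
$$\begin{pmatrix}\frac12&M\\1-M^\top&\frac12\end{pmatrix},$$
with constants understood entrywise.

Since $M\ge\frac12$, this matrix is SST. To see this, list the column players by decreasing columns of $M$, followed by the row players by increasing rows. The additional observations are independent of everything above, so we may condition on them.

If both off-diagonal blocks are observed, an entry of $M$ is seen at most twice as often. This changes only the constant in Lemma 11. For large $n_0$ we have $n\ge n_0/3$, $D\ge n_0^{10^{-6}}$ and $n^{1+1/40000}/1024\ge n_0^{1+10^{-5}}$. This proves Theorem 2. ∎

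## 4. Proof of Theorem 3

**Upper bound.** This is the standard spectral argument. A unimodal column with entries in $[0,1]$ has total variation at most two. Averaging over consecutive blocks of $r=\lceil\sqrt n\rceil$ rows in the true order gives a matrix $M_r$ of rank at most $r$ with $\|M-M_r\|_F^2\le2nr$. The rank-$r$ truncated SVD of the data $Y$ has squared error $O(\|M-M_r\|_F^2+r\|Y-M\|^2)$. Its expectation is $O(n^{3/2})$.

**Lower bound.** We use the following form of the planted clique hypothesis. Fix $\varepsilon\in(0,\frac12)$ and put $q_0=n^{-1/2-\varepsilon}$. No randomized polynomial-time test distinguishes, with error tending to zero, between $G(2n,\frac12)$ and the same graph with a clique planted on a set containing each vertex independently with probability $q_0$.

The reduction plants additional cliques, an idea used in [Du, KVWX]. Put $K=\lfloor1/q_0\rfloor$ and $q=q_0/(1+(K-1)q_0)$.

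Give each vertex, independently, one of the labels $2,\dots,K$, with probability $q$ each. For the analysis, give the remaining clique vertices label 1 and all other remaining vertices label 0. In the planted case, the labels are independent and every nonzero label has probability $q$.

Let $Y$ be the adjacency matrix between the two halves of the graph. Redraw each entry that has an endpoint labelled at least 2: use 1 if the two labels agree, and a fair coin otherwise.

Given the labels, $Y$ has independent Bernoulli entries. Their means $M_{ij}$ equal 1 when the labels agree and are nonzero, and equal $\frac12$ otherwise. Sorting the rows by label makes every column unimodal.

Suppose an estimator has risk $O(n^{3/2-2\varepsilon})$. Put $k=nq\asymp n^{1/2-\varepsilon}$. By symmetry among the nonzero labels, its expected error on the rows labelled 1 is $O(n^{3/2-2\varepsilon}/K)=o(k^2)$.

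With probability tending to one, $(1+o(1))k$ rows and $(1+o(1))k$ columns have label 1, and one of these rows $i$ has squared error $o(k)$. The set $\{j:\hat M_{ij}>3/4\}$ then differs from the set of columns labelled 1 in $o(k)$ places.

Accept if, for some $i$, this set has at least $k/2$ vertices and edge density at least $0.9$ in the original graph. The test accepts with probability tending to one in the planted case. By a union bound, $G(2n,\frac12)$ has no such set with probability tending to one. This contradicts the hypothesis. Since $\varepsilon$ was arbitrary, the theorem follows. ∎

## References

- [B] D. Brillinger. The calculation of cumulants via conditioning. *Ann. Inst. Statist. Math.*, 1969.
- [BCV] C. Berenfeld, A. Carpentier, N. Verzelen. Seriation of Toeplitz and latent position matrices: optimal rates and computational trade-offs. 2024.
- [C] S. Chatterjee. Matrix estimation by universal singular value thresholding. *Ann. Statist.*, 2015.
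- [CV] A. Carpentier, N. Verzelen. Statistical and computational challenges in ranking. arXiv:2512.21111.
- [DKKLMS] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
- [DKS] I. Diakonikolas, D. Kane, A. Stewart. List-decodable robust mean estimation and learning mixtures of spherical Gaussians. STOC 2018.
- [Du] S. Dughmi. On the hardness of signaling. arXiv:1402.4194.
- [EGV] B. Even, C. Giraud, N. Verzelen. Computational barriers for permutation-based problems, and cumulants of weakly dependent random variables. arXiv:2507.07946.
- [FMR] N. Flammarion, C. Mao, P. Rigollet. Optimal rates of statistical seriation. arXiv:1607.02435.
- [GCV] M. Graf, A. Carpentier, N. Verzelen. Optimal level set estimation for non-parametric tournament and crowdsourcing problems. arXiv:2408.15356.
- [KVWX] P. Kothari, S. Vempala, A. Wein, J. Xu. Is planted coloring easier than planted clique? arXiv:2303.00252.
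- [LM] A. Liu, A. Moitra. Better algorithms for estimating non-parametric models in crowd-sourcing and rank aggregation. COLT 2020.
- [M] S. Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318.
- [MPW] C. Mao, A. Pananjady, M. Wainwright. Towards optimal estimation of bivariate isotonic matrices with unknown permutations. arXiv:1806.09544.
- [PCV] E. Pilliat, A. Carpentier, N. Verzelen. Optimal rates for ranking a permuted isotonic matrix in polynomial time. arXiv:2310.01133.
- [SBGW] N. Shah, S. Balakrishnan, A. Guntuboyina, M. Wainwright. Stochastically transitive models for pairwise comparisons: statistical and computational issues. *IEEE Trans. Inf. Theory*, 2017.
- [SBW] N. Shah, S. Balakrishnan, M. Wainwright. Feeling the Bern: adaptive estimators for Bernoulli probabilities of pairwise comparisons. *IEEE Trans. Inf. Theory*, 2019.
- [SW] T. Schramm, A. Wein. Computational barriers to estimation from low-degree polynomials. arXiv:2008.02269.
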